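# Products of Two Eisenstein Series in Higher Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that products of two Eisenstein series of fixed weights span all cusp forms on Siegel, Hermitian and Picard modular varieties of any dimension. The same holds on every Shimura variety whose group contains a rational long root $\mathrm{SL}_2$, and on every noncompact ball quotient of finite volume, arithmetic or not. The weights are arbitrary in the range of convergence. Over $\mathbb Q$, the level of the Eisenstein series is polynomial in the level of the cusp form. The proof replaces Rankin's Euler product by the separability of a double coset.

**Klingen Eisenstein series ▪ periods ▪ ball quotients**
**MSC Primary: 11F55 ▪ MSC Secondary: 11F46, 11F67**

## Introduction

Rankin [Ra] computed the scalar product of a level one eigenform with a product of two Eisenstein series. By the work of Kohnen and Zagier [KZ], his formula implies
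$$\mathrm M_\kappa=\mathrm E_\kappa+\sum_{k+l=\kappa}\mathrm E_k\cdot \mathrm E_l .$$
Higher levels were treated in [BG] and [DN], among others. Westerholt-Raum [WR] fixed the two weights and showed that all cusp forms for congruence subgroups are still obtained if the level may grow. Raum and Xià [RX] extended this to all positive weights, with level bounds for $k+l\ge3$.

These results concern elliptic modular forms, and they rest on the Euler product in Rankin's formula. No such Euler product is available for general groups, and a nonarithmetic lattice does not even have Hecke operators. We show that the spanning theorem nevertheless holds in both of the following settings.

**(A)** $F$ is a totally real field of degree $d$, and $\mathbf G$ is a simply connected, absolutely almost simple $F$-group. The group $G=\mathbf G(F\otimes\mathbb R)$ has a Hermitian symmetric space $D$. There is an $F$-embedding $\iota:\mathrm{SL}_2\to\mathbf G$ that over $\overline F$ is the one attached to a long root. The lattice $\Gamma\subset \mathbf G(F)$ is any arithmetic subgroup.

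**(B)** $G=\mathrm{SU}(n,1)$ with $n\ge1$, $D$ is the ball, and $\Gamma$ is any lattice that is not cocompact. We put $d=1$.

Let $h$ be the dual Coxeter number, so $h=n+1$ in (B). Setting (A) includes:

- $\mathrm{Sp}_{2n}$, with $h=n+1$;
- special unitary groups of isotropic Hermitian forms in $m$ variables over CM fields, with $h=m$;
- spin groups of signature $(n,2)$, $n\geq3$, and Witt index $2$, with $h=n$;
- Baily's group of type $E_7$, with $h=18$.

We write $\mathrm S_k(\Gamma)$ for the space of cusp forms of weight $k$. The space $\mathrm E_k(\Gamma)$, defined in Section 2, is spanned by Eisenstein series attached to boundary components of maximal dimension. For ball quotients and Hilbert modular varieties these are the usual series attached to cusps. For $\mathrm{Sp}_{2n}$ they are Klingen series from degree $n-1$.

**Theorem I.** *In setting (A) or (B), let $k,l>2h-2$ be integers. There is a subgroup $\Gamma'\subset\Gamma$ of finite index such that*
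$$\mathrm S_{k+l}(\Gamma)\subseteq \mathrm E_k(\Gamma')\cdot \mathrm E_l(\Gamma').$$
*In (A), one can take for $\Gamma'$ the intersection of $\Gamma$ with a congruence subgroup.*

The right hand side denotes the linear span of products.

**Theorem II.** *In setting (A), let $F=\mathbb Q$ and $k,l>2h-2$. Define $\Gamma(N)$ by a fixed embedding $\mathbf G\subset\mathrm{SL}_m$. There is a constant $C$ such that every $N\ge2$ has a multiple $M\le N^C$ with*
$$\mathrm S_{k+l}(\Gamma(N))\subseteq \mathrm E_k(\Gamma(M))\cdot \mathrm E_l(\Gamma(M)).$$

**Corollary III.** *Let $k,l>2n$. Every Siegel modular form of degree $n$ and weight $k+l$ for a congruence subgroup is a linear combination of products of two Siegel or Klingen Eisenstein series of weights $k$ and $l$. Likewise, in (B), Theorem I holds for all modular forms.*

**Remark.**
(1) The condition $k,l>2h-2$ is the usual condition for absolute convergence. The central case $k=l$ is included.

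(2) Theorem I applies to the components of any vector valued cusp form whose type has finite image. The kernel need not be a congruence subgroup.

(3) We make no claim about smaller weights, about groups without $\iota$, or about products of Siegel Eisenstein series alone. The proof of Theorem II uses compactness and does not compute $C$.

### Method of proof

The trace of a product of two Eisenstein series is a sum over pairs of boundary points. As the level grows, only one orbit of pairs survives, because a certain double coset is closed in the profinite topology. We choose the two points on a projective line. A beta integral then shows that the surviving sum represents a period along the geodesic, or flat, between them. It remains to prove that these periods determine a cusp form. For $d=1$ we do this without $L$-functions. For $d>1$ we use a theorem of Rohrlich [Ro].

Several ingredients have predecessors. Our series are Poincaré–Eisenstein series in the sense of Baily and Borel [BB]. For $\mathrm{SL}_2$ the surviving sum is Cohen's kernel; see [KZ, DO], and [CZ] for Hilbert modular forms. Integrals of the Bergman kernel along closed geodesics appear in [BPU]. Our comparison of two geodesics with a common endpoint is modelled on Livšic's theorem, which Foth and Katok [FKa] used to span cusp forms by series attached to closed geodesics.

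## 1 Preliminaries

Throughout, $\kappa=k+l$, and by symmetry we assume $k\ge l$. The letters $c,C$ denote positive constants that may change from line to line, and $\|g\|$ is a matrix norm on $G$.

### 1.1 Modular forms and kernel functions

Let $d=1$ first. Let $V$ be the fundamental representation attached to the noncompact simple root. Then $D\subset\mathbb P(V)$. Write $\mathcal D\subset V\smallsetminus0$ for the cone over $D$, and $\overline{\mathcal D}$ for its closure in $V\smallsetminus 0$. There is a $G$-invariant Hermitian form $\langle\ ,\ \rangle$ on $V$, linear in the first variable and positive on $\mathcal D$. In (B) we have $V=\mathbb C^{n+1}$ and $\mathcal D=\{\langle z,z\rangle>0\}$.

For general $d$ we take products over the real places. Operations on vectors are componentwise. Scalars such as $\langle z,w\rangle^{-k}$, or $t^k$ for $t\in\mathbb R_+^d$, denote the product of their components.

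A function of weight $k$ is a holomorphic function $f$ on $\mathcal D$ that is homogeneous of degree $-k$ at each place. Put
$$(f|g)(z)=f(gz),\qquad |f|_k(z)=|f(z)|\langle z,z\rangle^{k/2},\qquad e_{k,w}(z)=\langle z,w\rangle^{-k}.$$
Modular forms are the $\Gamma$-invariant functions of moderate growth, and they form a finite dimensional space. Cusp forms are those with $|f|_k$ bounded. They decay rapidly. Fix $o\in\mathcal D$ with $\langle o,o\rangle=1$, and set
$$(f,f')=\int_{\Gamma\backslash G}f(go)\overline{f'(go)}\,dg .$$

In Harish-Chandra coordinates, $\langle z,w\rangle^{-h}$ is the Bergman kernel. We use the following standard facts [FKo].

**(K1)** We have $\langle z,w\rangle\ne0$ for $z\in\mathcal D$ and $w\in\overline{\mathcal D}$. By compactness, $|\langle z,w\rangle|\asymp\|w\|$ at each place, for $z$ in a compact set.

**(K2)** For real $k>2h-2$, the function $|\langle go,o\rangle|^{-k}$ is integrable on $G$. For integral $k>2h-2$ and $w\in\mathcal D$,
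$$\sum_{\gamma\in\Gamma}e_{k,w}|\gamma=c_k\sum_i\overline{f_i(w)}\,f_i ,$$
where $(f_i)$ is an orthonormal basis of $\mathrm S_k(\Gamma)$ and $c_k>0$ is independent of $\Gamma$.

**(K3)** In Cartan coordinates, $|\langle go,o\rangle|=\prod\cosh r_i\gg\|g\|^c$.

### 1.2 Cusp vectors

In (A), choose $o$ on a line fixed by $\iota(\mathrm{SO}(2)^d)$, and put $a(t)=\iota(\mathrm{diag}(t,t^{-1}))$.

Consider one real place. The noncompact simple root is long and has coefficient one in the highest root. Hence the weights of $a$ on $V$ lie in $\{-1,0,1\}$, and $V$ is a sum of trivial and standard representations of $\mathrm{SL}_2$. Stabilizers in $D$ are compact, so $o$ is not fixed by $\mathrm{SL}_2(\mathbb R)$. It therefore generates a standard representation $\Pi$. The form on $\Pi$ has signature $(1,1)$, and its positive vectors lie in $\mathcal D$.

Let $v_0,x_0\in\Pi$ have weights $1,-1$, with $\langle v_0,x_0\rangle=1$ at each place. Let $U_{v_0}$ and $U_{x_0}$ be the unipotent $F$-groups given by the positive and negative weights of $a$. They fix $v_0$ and $x_0$, respectively.

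A *cusp vector* is a multiple of $gv_0$ with $g\in\mathbf G(F)$. An *admissible pair* is a pair $(v,x)$ of multiples of $gv_0$ and $gx_0$ with $\langle v,x\rangle>0$ at each place. Conjugation by $g$ attaches $U_v$, $U_x$ and $a$ to it. Let $\Lambda$ be the group of totally positive units $\varepsilon$ with $a(\varepsilon)\in\Gamma$. It has finite index in $\mathcal O_F^\times$.

In (B), a *cusp vector* is a vector $v$ that spans a parabolic fixed point of $\Gamma$, and $U_v$ is the unipotent radical of the stabilizer of that point. A pair of cusp vectors is *admissible* if $\langle v,x\rangle>0$. We let $a(t)$ act by $t$ on $v$, by $t^{-1}$ on $x$, and trivially on their complement. We put $\Lambda=1$. The cusps are dense in $\partial D$. By [GR], $\Gamma\cap U_v$ is a lattice in $U_v$, and each cusp has a precisely invariant horoball.

In both settings we attach to an admissible pair the groups
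$$A=(\Gamma\cap U_v)\,a(\Lambda),\qquad B=(\Gamma\cap U_x)\,a(\Lambda).$$
They fix $e_{k,v}$ and $e_{l,x}$, respectively, and $A\cap B=a(\Lambda)$.

## 2 Eisenstein Series

Put $y_v(g)=|\langle go,v\rangle|^{-1}$. By (K1), we have $y_v(gg')\ll\|g'\|^Cy_v(g)$.

**Lemma 2.1.** *For real $k>2h-2$, the series $\sum_{\gamma\in A\backslash\Gamma}y_v(\gamma g)^k$ converges locally uniformly and is $O(\|g\|^C)$. If $d=1$, then*
$$y_v(\gamma)\ll\Big(\min_{u\in A}\|u\gamma\|\Big)^{-c}\qquad(\gamma\in\Gamma).\tag{2.1}$$

*Proof.* After a conjugation, we may assume that $o$ lies in the plane of $v$ and $x$. Let $L$ be the connected centralizer of the corresponding $\mathrm{SL}_2$, and let $K$ be the stabilizer of the line of $o$. We can write $g=u\,a(t)\,\ell\,\varkappa$ in $U_v\,a(\mathbb R_+^d)\,L\,K$. Haar measure is $t^{2-2h}\,du\,d^\times t\,d\ell\,d\varkappa$.

The group $L$ acts on the multiplicity space of the standard representation. Hence $\langle\ell o,v\rangle$ is a constant multiple of $\langle \ell o,o\rangle$, and
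$$y_v(g)\asymp t\,|\langle\ell o,o\rangle|^{-1}.\tag{2.2}$$

The product $\prod t_\sigma$ is bounded on $\Gamma$. In (B) this follows from the invariant horoballs. In (A), let $X$ be a rational nonzero vector of weight $2$ in the Lie algebra. Then $\|\mathrm{Ad}(\gamma^{-1})X\|_\sigma\asymp t_\sigma^{-2}$. The product of these norms is bounded below, because the vectors lie in a fixed $\mathcal O_F$-lattice.

Let $\Omega$ be a compact neighborhood of $1$. The sets $\gamma g\Omega$ overlap at most $O(\|g\|^C)$ times, and $\prod t_\sigma\ll\|g\|^C$ on them. The group $A$ is cocompact in $U_v\cdot\{a(t):\prod t_\sigma=1\}$. So the series is at most a constant times
$$\|g\|^C\int_0^{C\|g\|^C}s^{k-2h+2}\,d^\times s\ \int_L|\langle\ell o,o\rangle|^{-k}\,d\ell .$$
The last integrand is integrable on $G$ by (K2). By (K1), it changes by bounded factors under right translation by $\Omega$. It is therefore integrable on $L$.

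Finally, (2.1) follows from (2.2), the bound on $t$, and (K3). ∎

**Definition 2.2.** The Eisenstein series $E_{k,v,\Gamma}$ is the sum of the distinct functions in the orbit $e_{k,v}|\Gamma$. The space $\mathrm E_k(\Gamma)$ is the span of these series over all cusp vectors $v$.

The series is a positive multiple of $\sum_{A\backslash\Gamma}e_{k,v}|\gamma$, so it is a modular form. By unfolding, it is orthogonal to cusp forms. Splitting orbits shows that $\mathrm E_k(\Gamma)\subset\mathrm E_k(\Gamma')$ if $\Gamma'\subset\Gamma$ has finite index.

**Lemma 2.3.** *In the setting of Theorem II, the product $E_{k,v_0,\Gamma(M)}E_{l,x_0,\Gamma(M)}$ is a cusp form for all large $M$.*

*Proof.* The maximal rational boundary components are those that contain cusp vectors. Their closures cover the boundary [BB]. Restriction to the component of a cusp vector $w$ is given by $\lim_{t\to\infty}t^{-k}f|a(t)$, with $a$ attached to $w$.

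Decompose a cusp vector as $v=v_1+v_0'+v_{-1}$ according to the weights of $a$. Then
$$t^{-k}(e_{k,v}|a(t))(z)=\langle z,\ v_1+tv_0'+t^2v_{-1}\rangle^{-k}.$$
By (K1), this is dominated by a multiple of $|e_{k,v}(z)|$. It tends to zero unless $v=v_1$, that is, unless $v$ lies in the component of $w$.

Hence the product vanishes on the boundary unless the components of $v_0$ and $x_0$ are $\Gamma(M)$-equivalent. In that case, primitive integral generators of the centers of $\mathrm{Lie}\,U_{v_0}$ and $\mathrm{Lie}\,U_{x_0}$ are congruent up to sign modulo $M$. This fails for large $M$. ∎

## 3 Periods

For a cusp form $f$ of weight $\kappa$ and an admissible pair, put
$$P(f;v,x)=\int_{\Lambda^2\backslash\mathbb R_+^d}f(tv+x)\,t^k\,d^\times t .$$
The integral converges by rapid decay. Rescaling the pair or shrinking $\Lambda$ multiplies it by a nonzero constant.

### 3.1 The kernel of a period

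**Proposition 3.1.** *The series*
$$R_{v,x}=\sum_{\gamma\in(A\cap B)\backslash\Gamma}(e_{k,v}\,e_{l,x})|\gamma$$
*is a cusp form. For $f\in\mathrm S_\kappa(\Gamma)$ we have $(f,R_{v,x})=c\,P(f;v,x)$, with $c>0$ independent of $\Gamma$.*

*Proof.* The series converges absolutely, since it is a subseries of a product of two Eisenstein series.

Consider one place, and let $z\in\mathcal D$. We have $tv+x\in\overline{\mathcal D}$ whenever $\mathrm{Re}\,t\ge0$. By (K1), the number $\zeta=\langle z,x\rangle/\langle z,v\rangle$ therefore has positive real part. Euler's integral
$$\int_0^\infty t^k(t+\zeta)^{-\kappa}\,d^\times t=\mathrm B(k,l)\,\zeta^{-l}$$
gives
$$\mathrm B(k,l)^d\,e_{k,v}\,e_{l,x}=\int_{\mathbb R_+^d}e_{\kappa,tv+x}\,t^k\,d^\times t .$$

Since $|t+\zeta|\ge(t+|\zeta|)/\sqrt2$, the integral of the absolute value is $O(|e_{k,v}e_{l,x}|)$, uniformly in $z$. We may thus interchange summation and integration. The element $a(\varepsilon)$ acts by $t\mapsto\varepsilon^{2}t$. Using (K2), we obtain
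$$\mathrm B(k,l)^dR_{v,x}=\int_{\Lambda^2\backslash\mathbb R_+^d}\sum_{\gamma\in\Gamma}(e_{\kappa,tv+x}|\gamma)\,t^k\,d^\times t=c_\kappa\sum_i\overline{P(f_i;v,x)}\,f_i .\qquad∎$$

### 3.2 A differential equation

Let $v_1,v_2$ be isotropic vectors with $\langle v_1,v_2\rangle=1$. Let $f$ have weight $\kappa$ on the positive cone of their span. Assume that $|f|_\kappa\le1$, and that $f$ decays rapidly in horodiscs at $v_1$ and $v_2$. Put $\varphi(\alpha)=f(\alpha v_1+v_2)$ for $\mathrm{Re}\,\alpha>0$, so that $|\varphi(\alpha)|\le(2\,\mathrm{Re}\,\alpha)^{-\kappa/2}$.

Let $x=\alpha v_1+v_2$ with $\alpha\in i\mathbb R\smallsetminus0$, and put $u_i=v_i/\langle v_i,x\rangle$. Suppose for the moment that $f$ also decays rapidly at $x$. The substitutions $\xi=\alpha+t$ and $\xi=\alpha^2/(\alpha-t)$ give
$$P(f;u_1,x)=\int_\alpha^\infty\varphi(\xi)(\xi-\alpha)^{k-1}d\xi,\qquad P(f;u_2,x)=\int_\alpha^0\varphi(\xi)\Big(\frac\xi\alpha\Big)^{l-1}(\xi-\alpha)^{k-1}d\xi .\tag{3.1}$$
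Move both paths through $\xi=1$. The difference of the two periods becomes
$$\Psi_f(\alpha)=\int_\alpha^1\varphi(\xi)(\xi-\alpha)^{k-1}\Big(1-\Big(\frac\xi\alpha\Big)^{l-1}\Big)d\xi+Q_f(\alpha).\tag{3.2}$$

Here $Q_f$ collects the integrals from $1$ to $\infty$ and from $1$ to $0$. Put $p(s)=s(s-1)\cdots(s-k+1)$. Then $Q_f$ is a linear combination of powers $\alpha^s$ with $p(s)\,p(s+l-1)=0$.

On the segment from $\alpha$ to $1$, the integrand in (3.2) is $O(|\xi-\alpha|^{k-\kappa/2})=O(1)$, locally uniformly in $\alpha\neq0$. So (3.2) makes sense without any decay at $x$. It defines a function that is holomorphic for $\mathrm{Re}\,\alpha>0$ and continuous up to $i\mathbb R\smallsetminus0$.

**Lemma 3.2.** *Let $f_j$ be functions as above that converge locally uniformly to $f$. Suppose that $\Psi_{f_j}(\alpha)\to0$ on a dense subset of $i\mathbb R$. Then, with $\theta=\alpha\,d/d\alpha$,*
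$$\big(p(\theta+l-1)-p(\theta)\big)\big(\alpha^kf(\alpha v_1+v_2)\big)=0 .\tag{3.3}$$

*Proof.* By dominated convergence, the integrals in (3.2) converge to the one for $f$. The Laurent polynomials $Q_{f_j}$ thus converge at infinitely many points, so they converge to some $Q$ of the same shape. The limit $\Psi$ vanishes on $i\mathbb R\smallsetminus0$ by continuity, and identically by Schwarz reflection.

Write $\Psi=\Psi_1-\Psi_2+Q$, according to the two terms of the last factor in the integrand. Since $p(\theta)=\alpha^k(d/d\alpha)^k$, we have
$$p(\theta)\Psi_1=p(\theta+l-1)\Psi_2=(-1)^k(k-1)!\,\alpha^k\varphi .$$
Applying $p(\theta)\,p(\theta+l-1)$ to $\Psi=0$ yields (3.3). ∎

**Lemma 3.3.** *Let $f$ have weight $\kappa$ on the positive cone of a Hermitian space of signature $(1,n)$. If (3.3) holds for a dense set of pairs $(v_1,v_2)$, then $f=0$.*

*Proof.* By continuity, (3.3) holds for all isotropic pairs with $\langle v_1,v_2\rangle=1$. Fix such a pair. Since $l\ge2$, equation (3.3) is a nontrivial Euler equation. Hence the restriction of $f$ to the disc continues analytically across each boundary point other than $v_1$ and $v_2$. A second pair on the same circle shows that it also continues across these two.

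Thus $\varphi$ is holomorphic at $0$, and the Euler equation forces it to be a polynomial. But $\varphi(\alpha)=\alpha^{-\kappa}f(v_1+v_2/\alpha)$ tends to $0$ at infinity. So $\varphi=0$. ∎

### 3.3 Periods determine cusp forms

**Proposition 3.4.** *In (A), let $F=\mathbb Q$. Let $f_j$ be cusp forms of weight $\kappa$ for possibly different arithmetic groups, with $|f_j|_\kappa\le1$. Suppose that they converge locally uniformly to $f$, and that $P(f_j;v,x)\to0$ for every admissible pair. Then $f=0$.*

*Proof.* Let $g\in\mathbf G(\mathbb Q)$. The restrictions of $f_j|g$ to $\Pi$ are cusp forms for arithmetic subgroups of $\mathrm{SL}_2(\mathbb Q)$. Any two distinct rational points on the boundary circle give an admissible pair. By (3.1), Lemma 3.2 applies to all rational $v_1,v_2$. Lemma 3.3 then gives $f(go)=0$. Since $\mathbf G(\mathbb Q)$ is dense in $G$, we have $f=0$. ∎

**Theorem 3.5.** *In (A) or (B), a cusp form $f$ of weight $\kappa$ with $P(f;v,x)=0$ for all admissible pairs is zero.*

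*Proof.* Case (A) with $d=1$ is contained in Proposition 3.4.

*Case (B).* Scale $f$ so that $|f|_\kappa\le 1$. Fix cusp vectors with $\langle v_1,v_2\rangle=1$. For any isotropic $x$ that is not a multiple of $v_1$ or $v_2$, put $u_i=v_i/\langle v_i,x\rangle$ and
$$\Delta(x)=\int_0^\infty\big(f(x+tu_1)-f(x+tu_2)\big)\,t^{k-1}\,dt .$$

The vector $u_2-u_1$ is orthogonal to $x$. Hence $z=x+tu_1+s(u_2-u_1)$ satisfies $\langle z,z\rangle\ge t$ for small $t$ and complex $|s|\le c\sqrt t$. Cauchy's estimate in $s$ gives
$$f(x+tu_1)-f(x+tu_2)\ll t^{1/2-\kappa/2},$$
locally uniformly in $x$. As $k\ge\kappa/2$, the integral converges at $0$. It converges locally uniformly at $\infty$, because $f$ is a cusp form. So $\Delta$ is continuous. It vanishes at all cusp vectors, and hence everywhere.

Now take $x=\alpha v_1+v_2$, and cut off the integral at $t=\epsilon$. Under the substitutions in (3.1), the two paths start at $\alpha+\epsilon$ and at $\alpha+\epsilon+O(\epsilon^2)$. Replacing the second point by the first costs $O(\epsilon^{k+1-\kappa/2})$. Therefore $\Psi_f(\alpha)=\Delta(x)=0$. Lemmas 3.2 and 3.3 give $f=0$.

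*Case (A) with $d>1$.* Conjugate $\iota$ by a diagonal element of $\mathrm{GL}_2(F)$ with suitable signs, so that the disc in $\Pi$ is the upper half plane at each place. Let $g\in\mathbf G(F)$. The restriction $\varphi$ of $f|g$ is a Hilbert cusp form of parallel weight $\kappa$. By [Se], its group is a congruence subgroup.

By assumption, $\int(\varphi|\delta)(it)\,t^k\,d^\times t=0$ for all $\delta\in\mathrm{SL}_2(F)$. The same then holds for all $\delta\in\mathrm{GL}_2^+(F)$. By density of $\mathbf G(F)$, it suffices to deduce that $\varphi=0$.

Suppose that $\varphi\ne0$. By [Ch], there is a compact open subgroup $K_f\subset\mathrm{GL}_2(\mathbb A_{F,f})$ such that $\mathrm{GL}_2^+(F)\cap K_f$ fixes $\varphi$. Lift $\varphi$ to $\mathrm{GL}_2(F)\,\mathrm{GL}_2^+(F\otimes\mathbb R)\,K_f$, and extend it by zero. The classical components of its finite adelic translates are zero or rational translates of $\varphi$. The span of these translates contains all lowest weight vectors $\Phi$ of some unitary cuspidal representation $\pi$.

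For a Hecke character $\chi$ of finite order, the integral
$$\int_{F^\times\backslash\mathbb A_F^\times}\Phi(\mathrm{diag}(y,1))\,\chi(y)\,|y|^{k-\kappa/2}\,d^\times y$$
is a finite combination of the above periods, so it vanishes. For suitable $\Phi$, it is a nonzero multiple of $L(k-\frac{\kappa-1}2,\pi\otimes\chi)$. The archimedean factors are $(2\pi)^{-k}(k-1)!$ for either sign of $\chi$.

Rohrlich's theorem [Ro] states that for every $s_0\in\mathbb C$ there are characters $\chi$ of finite order with $L(s_0,\pi\otimes\chi)\ne0$. This is a contradiction. ∎

## 4 Products of Eisenstein Series

### 4.1 Traces of products

Fix an admissible pair. For a normal subgroup $\Gamma'\subset\Gamma$ of finite index, put
$$T_{\Gamma'}=\sum_{\substack{\gamma\in A\backslash\Gamma,\ \delta\in B\backslash\Gamma\\ \gamma\delta^{-1}\in A\Gamma'B}}(e_{k,v}|\gamma)\,(e_{l,x}|\delta).\tag{4.1}$$

**Lemma 4.1.** *The function $T_{\Gamma'}$ is a positive multiple of the trace of $E_{k,v,\Gamma'}E_{l,x,\Gamma'}$ to $\Gamma$. In particular, it lies in $\mathrm E_k(\Gamma')\cdot\mathrm E_l(\Gamma')$. The terms with $\gamma\delta^{-1}\in AB$ sum to $R_{v,x}$.*

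*Proof.* Up to positive factors, the two Eisenstein series are sums over $A\backslash A\Gamma'$ and $B\backslash B\Gamma'$. The term $(A\gamma,B\delta)$ occurs in the translate of their product by $\eta\in\Gamma'\backslash\Gamma$ exactly if
$$\eta\in A\Gamma'\gamma\cap B\Gamma'\delta .$$
This set is nonempty exactly if $\gamma\delta^{-1}\in A\Gamma'B$. It is then a coset of $A\Gamma'\cap B\Gamma'$. So all terms of (4.1) occur equally often.

The pairs with $\gamma\delta^{-1}\in AB$ form the $\Gamma$-orbit of $(A,B)$, whose stabilizer is $A\cap B$. ∎

### 4.2 Separability

**Lemma 4.2.** *In (B), assume that $\Gamma$ is torsion free. In both settings there is a decreasing sequence of normal subgroups $\Gamma_j\subset\Gamma$ of finite index such that $\bigcap_jA\Gamma_jB=AB$ for every admissible pair. In (A), they are defined by congruences.*

*Proof.* We begin with a general observation. Let $\mathbf H_1,\dots,\mathbf H_r\subset\mathrm{GL}_m$ be $\mathbb Q$-groups whose product map is injective on geometric points. Let $H_i\subset\mathbf H_i(\mathbb Z)$ be congruence subgroups. Then $H_1\cdots H_r$ is closed in $\mathrm{GL}_m(\mathbb Z)$ for the congruence topology.

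Indeed, by compactness, an element $\gamma$ of the closure factors as $\gamma_1\cdots\gamma_r$, with $\gamma_i$ in the closure of $H_i$ in $\mathbf H_i(\widehat{\mathbb Z})$. The fiber of the product map over $\gamma$ is thus nonempty. It consists of one geometric point, which must be rational. So each $\gamma_i$ is rational, and hence lies in $H_i$.

In (A), embed $\Gamma$ in $\mathrm{GL}_m(\mathbb Z)$ by restriction of scalars. Apply the observation to
$$AB=(\Gamma\cap U_v)\,a(\Lambda)\,(\Gamma\cap U_x).$$
The product map is injective by the Bruhat decomposition. Arithmetic subgroups of unipotent groups are congruence subgroups. So are subgroups of finite index in $\mathcal O_F^\times$, by Chevalley's theorem [Ch]. We take for $\Gamma_j$ the kernel of reduction modulo $j!$.

In (B) with $n\ge2$, Baldi and Ullmo [BU, Theorem 1.3.1] show that $\mathrm{Ad}\,\Gamma$ is conjugate into the integral points of a form of $\mathrm{PU}(n,1)$ over a number field. Restriction of scalars embeds $\Gamma$ in some $\mathrm{GL}_m(\mathbb Z)$, and unipotent elements stay unipotent.

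Let $\mathbf A,\mathbf B$ be the Zariski closures of $A,B$ there. They are unipotent. The Zariski dense integral subgroups $A$ and $B$ are therefore arithmetic. If $\mathbf A\cap\mathbf B$ were nontrivial, it would contain a nontrivial rational point. A power of that point would lie in $A\cap B=1$, which is impossible. So the product map is injective, and the observation applies again.

In (B) with $n=1$, the group $\Gamma$ is free of finite rank. By [RZ], a product of finitely generated subgroups of a free group is closed in the profinite topology. Any cofinal sequence $\Gamma_j$ will do. ∎

### 4.3 Proof of Theorem I

In (B) we may pass to a torsion free subgroup. Let $W$ be the space of modular forms for $\Gamma$ that lie in $\mathrm E_k(\Gamma_j)\cdot\mathrm E_l(\Gamma_j)$ for some $j$. It has finite dimension, so a single $j$ serves for all of $W$.

By Lemmas 2.1, 4.1 and 4.2, the functions $T_{\Gamma_j}\in W$ converge pointwise to $R_{v,x}$. Hence $R_{v,x}\in W$ for every admissible pair. By Proposition 3.1 and Theorem 3.5, these kernels span $\mathrm S_\kappa(\Gamma)$. ∎

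### 4.4 Proof of Theorem II

Write $\Gamma(1)=\mathbf G(\mathbb Z)$ and $\|f\|_\infty=\sup|f|_\kappa$. Let $\mathfrak F$ be a finite union of rational translates of a Siegel set with $\Gamma(1)\mathfrak F=G$. For $f\in\mathrm S_\kappa(\Gamma(N))$, $\gamma_0\in\Gamma(1)$, $g\in\mathfrak F$ and every $r\ge0$, we have
$$|f(\gamma_0go)|\ll_r\|f\|_\infty\,(N^C/\|g\|)^r .\tag{4.2}$$
This is the standard estimate for a function with vanishing constant terms [MW, I.2.10]. It is uniform here, because the unipotent periods are $O(N)$, and Cauchy's estimate bounds all right derivatives in terms of $\|f\|_\infty$.

Call $f$ *orthogonal at level $M$* if it is orthogonal to all cusp forms in $\mathrm E_k(\Gamma(M))\cdot\mathrm E_l(\Gamma(M))$.

**Lemma 4.3.** *There is an integer $M_0$ with the following property. If $M_0N\mid M$ and $f\in\mathrm S_\kappa(\Gamma(N))$ is orthogonal at level $M$, then*
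$$|P(f;v_0,x_0)|\ll N^CM^{-c}\,\|f\|_\infty .$$

*Proof.* Let $(v,x)=(v_0,x_0)$, and write $A_N,B_N$ for the groups attached to $\Gamma(N)$. Apply Lemma 4.1 to $\Gamma(M)\subset\Gamma(N)$, and write $T_{\Gamma(M)}=R_{v,x}+T'$. If $M_0$ is large, Lemma 2.3 gives $(f,R_{v,x})=-(f,T')$.

Consider a term $(\gamma,\delta)$ of $T'$, and put $\eta=\gamma\delta^{-1}$. Then $\eta\equiv a_0b_0 \pmod M$ with $a_0\in A_N$ and $b_0\in B_N$, but $\eta\notin A_NB_N$. We claim that
$$\|a_1\eta b_1\|\gg M^c\qquad\text{for all }a_1\in A_1,\ b_1\in B_1.\tag{4.3}$$

The set $U_vU_x$ is an orbit of a unipotent group. It is therefore a closed subvariety of the space of matrices, and it is isomorphic to $U_v\times U_x$. Fix integral polynomials that define it. They vanish modulo $M$ at $a_1\eta b_1$. If (4.3) fails, they vanish exactly, so $\eta=uu'$ with $u\in U_v$ and $u'\in U_x$.

The factor $u$ is a fixed polynomial in $\eta$ with rational coefficients. Choose $M_0$ divisible by their denominators. Then $u\equiv a_0\pmod{M/M_0}$. Hence $u\in A_N$ and $u'\in B_N$, a contradiction. This proves (4.3).

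Let $\gamma_0\in\Gamma(1)$. By (4.3), one of the cosets $A_1\gamma\gamma_0$ and $B_1\delta\gamma_0$ consists of matrices of norm $\gg M^c$. So (2.1) gives
$$y_v(\gamma\gamma_0g)\,y_x(\delta\gamma_0g)\ll\|g\|^CM^{-c}.$$
Extract the square root of this product from each term of $T'$. Apply Lemma 2.1 for $\Gamma(1)$ with the exponents $k-\frac12$ and $l-\frac12$. The indices $[A_1:A_N]$ and $[B_1:B_N]$ are $O(N^C)$, so
$$|T'(\gamma_0go)|\ll N^C\|g\|^CM^{-c}.$$
Integrate against $f$, using (4.2) and $[\Gamma(1):\Gamma(N)]\le N^C$. Proposition 3.1 completes the proof. ∎

For $g\in\mathbf G(\mathbb Q)$, let $D(g)$ be the product of the denominators of $g$ and $g^{-1}$. Suppose that $M_0ND(g)^2\mid M$, and let $f$ be as in the lemma. Then $f|g$ has level $ND(g)$ and is orthogonal at level $M/D(g)$. Hence
$$|P(f|g;v_0,x_0)|\ll(ND(g))^CM^{-c}\,\|f\|_\infty .\tag{4.4}$$

By (4.2), a nonzero $f\in\mathrm S_\kappa(\Gamma(N))$ attains $\|f\|_\infty$ at a point $\gamma_0go$ with $g\in\mathfrak F$ and $\|g\|\ll N^C$. Approximate the torus component of $g$ by the value at $2$ of a rational cocharacter. We obtain $g'\in\mathbf G(\mathbb Q)$ such that $|f|g'|_\kappa$ attains its maximum in a fixed compact subset of $D$. Moreover, $D(g')$ divides $D_02^e$, where $D_0$ is fixed and $2^e\ll N^C$.

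Choose $C_1$ large in terms of these exponents. Let $q(N)$ be the least power of $2$ that exceeds $N^{C_1}$. We claim that for some $j$ the level $M=j!\,N\,q(N)$ works for all $N$. This implies the theorem.

Suppose not. For each $j$ there is then a level $N_j$ and a form $f_j\in\mathrm S_\kappa(\Gamma(N_j))$ with $\|f_j\|_\infty=1$ that is orthogonal to
$$\mathrm S_\kappa(\Gamma(N_j))\cap\big(\mathrm E_k(\Gamma(M_j))\cdot\mathrm E_l(\Gamma(M_j))\big),\qquad M_j=j!\,N_j\,q(N_j).$$
Taking traces shows that $f_j$ is orthogonal at level $M_j$.

Choose $g_j'$ as above. By Montel's theorem, a subsequence of $f_j|g_j'$ converges to a nonzero function. For fixed $g\in\mathbf G(\mathbb Q)$, estimate (4.4) applies to $g_j'g$ once $j$ is large. It gives
$$P(f_j|g_j'g;v_0,x_0)\ll_g(j!)^{-c}.$$
This contradicts Proposition 3.4. ∎

### 4.5 Example: Siegel modular forms

Let $\mathbf G=\mathrm{Sp}_{2n}$, and let $o$ lie above $i1_n$. Let $\iota$ act on the last coordinate. Write $Z'$ for the upper left block of size $n-1$ of a point $Z$ in the Siegel half space. Up to constants,
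$$e_{k,v_0}(Z)=\det(Z'+i1_{n-1})^{-k},\qquad e_{l,x_0}(Z)=\det\big(Z+\mathrm{diag}(i1_{n-1},0)\big)^{-l},$$
and
$$P(f;v_0,x_0)=\int_0^\infty f\big(\mathrm{diag}(i1_{n-1},it)\big)\,t^k\,d^\times t .$$
Thus the Eisenstein series in Theorem I are Klingen lifts of Poincaré series of degree $n-1$. In each weight, all of them arise from one determinant by rational translation and summation.

*Proof of Corollary III.* We use the standard properties of Klingen series of weight greater than $2n$ and level at least $3$ [Kl, Ha]. Let $\phi$ be a cusp form on a boundary component $Y$ of degree $r<n$. Its series $E(\phi)$ restricts to $\phi$ on $Y$, and it vanishes on all inequivalent components of degree at most $r$.

Let $\phi$ have weight $\kappa$ and level $N\ge3$. We first show that $\phi=\sum\phi_i\psi_i$, with cusp forms $\phi_i,\psi_i$ on $Y$ of weights $k,l$ and of some level $M$. This is clear for $r=0$. For $r>0$, repeat the proof of Lemma 4.1 with $A=B=1$ and with an interior point $w$ in place of both $v$ and $x$. It shows that $\sum_\gamma e_{\kappa,w}|\gamma$ is a limit of traces of products of two Poincaré series. These limits span the cusp forms by (K2), and finite dimensionality gives the assertion.

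The trace of $\sum E(\phi_i)E(\psi_i)$ to level $N$ restricts to a positive multiple of $\phi$ on $Y$. It vanishes on all inequivalent components of degree at most $r$. Subtracting such forms for $r=0,\dots,n-1$ reduces any modular form to a cusp form, and Theorem I applies.

In (B), pass to a subgroup whose cusp stabilizers are unipotent. The product $E_{k,v,\Gamma}E_{l,v,\Gamma}$ has a nonzero constant term only at the cusp of $v$. So the same reduction applies. ∎
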